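\documentclass[letterpaper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\F}{\mathbb F}
\newcommand{\fa}{\mathcal A}
\newcommand{\fb}{\mathcal B}
\newcommand{\fc}{\mathcal C}
\newcommand{\fp}{\mathcal P}
\newcommand{\fq}{\mathcal Q}

\title{A proof of the Cranston--Rabern $5/6$ conjecture for vertex-transitive graphs of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In 2014 Cranston and Rabern conjectured that every vertex-transitive graph satisfies $\chi\leq\max\{\omega,\lceil(5\Delta+3)/6\rceil\}$. We prove this bound, which is sharp, for all sufficiently large $\Delta$. In fact we determine $\chi$ exactly whenever it exceeds $(\frac45+o(1))\Delta$: either $\chi=\omega$, or the graph is spanned by blown-up $5$-cycles and $\chi=\lceil 5\omega/4\rceil$. When $\omega\geq\frac23(\Delta+1)$ we prove the conjecture for every $\Delta$.
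\end{abstract}

\section{Introduction}

The chromatic number $\chi$ of a finite graph lies between its clique number $\omega$ and $\Delta+1$, where $\Delta$ is the maximum degree. It can exceed $\omega$ even when it is very close to $\Delta$, as the join of a $5$-cycle and a large clique shows. Cranston and Rabern proposed that this cannot happen in a vertex-transitive graph, and that the threshold lies at five sixths of the degree:

\begin{conjecture}[\cite{cr15}]\label{conj}
Every vertex-transitive graph satisfies $\chi\leq\max\left\{\omega,\left\lceil\frac{5\Delta+3}{6}\right\rceil\right\}$.
\end{conjecture}

The bound is attained by Catlin's graphs $C_5[K_t]$ \cite{catlin79}, in which the vertices of a $5$-cycle are replaced by cliques of size $t$ and consecutive cliques are completely joined. They have $\Delta=3t-1$, $\omega=2t$ and $\chi=\lceil 5t/2\rceil$.

Cranston and Rabern proved a fractional version of their conjecture, the bound $\chi\leq\max\{\omega,\Delta-1\}$ for $\Delta\geq13$, and the bound $\chi\leq\max\{\omega,c(\Delta+1)\}$ for some constant $c<1$. They also derived it from two other conjectures. The first is Reed's conjecture that $\chi\leq\lceil\frac12(\Delta+1+\omega)\rceil$ \cite{reed98}, and the second says that the strong chromatic number is at most $\frac52\Delta$. Towards the first, Murff and Arsiwalla \cite{ma26} recently proved that every graph satisfies $\chi\leq\lceil\frac34(\Delta+1)+\frac14\omega\rceil$. Towards the second, Haxell \cite{haxell08} proved the bound $(\frac{11}4+o(1))\Delta$. Used in the argument of \cite{cr15}, these two results give $c=\frac{11}{12}+o(1)$.

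We prove the exact bound for all but finitely many degrees:

\begin{theorem}\label{thm:main}
There is a $\Delta_0$ such that every vertex-transitive graph with $\Delta\geq\Delta_0$ satisfies
$$\chi\leq\max\left\{\omega,\left\lceil\frac{5\Delta+3}{6}\right\rceil\right\}.$$
The same bound holds, whatever the degree, for every vertex-transitive graph with $\omega\geq\frac23(\Delta+1)$.
\end{theorem}

We do not settle the case in which $\Delta<\Delta_0$ and $\omega<\frac23(\Delta+1)$, and we make no attempt to keep $\Delta_0$ small. For large $\Delta$ we deduce Theorem \ref{thm:main} from a stronger statement, which says that above $\frac45\Delta$ the only obstructions to colouring are cliques and Catlin's graphs:

\begin{theorem}\label{thm:exact}
For every $\epsilon>0$ there is a $\Delta_0$ such that every vertex-transitive graph $G$ with $\Delta\geq\Delta_0$ satisfies at least one of the following.
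\begin{enumerate}
\item[(i)] $\chi=\omega$.
\item[(ii)] $\omega$ is even, $G$ has a spanning subgraph consisting of disjoint copies of $C_5[K_{\omega/2}]$, and $\chi=\lceil5\omega/4\rceil$.
\item[(iii)] $\chi\leq(\frac45+\epsilon)\Delta$.
\end{enumerate}
\end{theorem}

In cases (i) and (ii), $\chi$ is the round-up of the fractional chromatic number.

\section{An outline of the proof}

We split the problem according to the size of $\omega$. Large cliques are treated through their intersection pattern, and for small cliques we can afford a bound with an error term. This division also appears, with threshold $\frac23(\Delta+1)$, in the work of King and Reed \cite{kingr16} and in \cite{cr15}. For Conjecture \ref{conj} that threshold leaves no room for error, so we lower it to $\frac35(\Delta+1)$.

Below the threshold we use the estimate $\chi\leq\frac12(\Delta+\omega)+o(\Delta)$, which we prove in Section \ref{sec:small} by moving the uncoloured vertices of a random optimal partial colouring. Above it, we show in Section \ref{sec:large} that the maximum cliques are either disjoint or arranged in blown-up cycles. The edges outside the maximum cliques are then dealt with by a strong colouring theorem, whose algebraic proof is in the appendix. Section \ref{sec:end} combines the cases.

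\section{Handling small cliques}\label{sec:small}

This section makes no use of symmetry.

\begin{theorem}\label{thm:small}
For every $\epsilon>0$ there is a $\Delta_0$ such that every graph with $\Delta\geq\Delta_0$ satisfies $\chi\leq\frac12(\Delta+\omega)+\epsilon\Delta$.
\end{theorem}

Fajtlowicz \cite{fajtlowicz84} obtained the corresponding bound on the stability number from the following observation: if $u$ lies in a maximum stable set, then the vertices whose only neighbour in the set is $u$ form a clique. We extend this observation to chains of exchanges. Exchanges that move an uncoloured vertex go back at least to Mozhan \cite{mozhan83}, and they are also the basis of \cite{crbig,ma26}.

We may assume $\epsilon<1$. Let $\delta=\epsilon/3$ and $M=\lceil2/\delta\rceil$, choose an integer $L\geq2$ with $(2/(2+\delta))^L\leq\delta/8$, and let $K=L^2M+1$. Let $G$ be a graph for which $\Delta$ is large in terms of these constants, and put
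$$q=\left\lceil\tfrac12(\Delta+\omega)+\delta\Delta\right\rceil.$$
A {\em state} is a proper partial colouring of $G$ with colours $1,\ldots,q$ in which as many vertices as possible are coloured. Its uncoloured vertices are called {\em holes}. A {\em trail} in a state $\psi$ is a path $v_0v_1\ldots v_L$ such that:
\begin{enumerate}
\item[(T1)] $v_L$ is a hole, and $v_0,\ldots,v_{L-1}$ are coloured with distinct colours;
\item[(T2)] for $0\leq i<L$, the only neighbour of $v_{i+1}$ with colour $\psi(v_i)$ is $v_i$;
\item[(T3)] for $1\leq i<L$, at most $M$ neighbours of $v_{i-1}$ have colour $\psi(v_i)$.
\end{enumerate}

\begin{lemma}\label{lem:two}
Let $v_0\ldots v_L$ and $v'_0\ldots v'_L$ be trails in a state $\psi$, with $v_0=v'_0$ and $v_L\neq v'_L$, and let $1\leq i\leq L$. Suppose that $\psi(v_j)=\psi(v'_j)$ for all $j<i$, and that no colour appears on both $\{v_i,\ldots,v_{L-1}\}$ and $\{v'_i,\ldots,v'_{L-1}\}$. Then $v_i$ and $v'_i$ are adjacent.
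\end{lemma}

\begin{proof}
By (T1) and the hypotheses, $v_j=v'_{j'}$ is only possible when $j=j'<i$. Let $s<i$ be the largest index with $v_s=v'_s$, so that the two trails are disjoint after $v_s$. Suppose $v_i$ and $v'_i$ are nonadjacent. Uncolour $v_s$, and for each $j$ with $s\leq j<L$ give $v_{j+1}$ the colour $\psi(v_j)$ and give $v'_{j+1}$ the colour $\psi(v'_j)$.

For $j\geq i$, the class of colour $\psi(v_j)$ loses $v_j$ and gains $v_{j+1}$, so it remains stable by (T2). The same goes for the colour $\psi(v'_j)$. For $s\leq j<i$, the class of colour $\psi(v_j)$ loses $\{v_j,v'_j\}$ and gains $v_{j+1}$ and $v'_{j+1}$. By (T2) these two vertices have no neighbour in the rest of the class. They are also nonadjacent to each other, by assumption if $j+1=i$, and otherwise because they have the same colour in $\psi$. So the new partial colouring is proper. We have filled two holes and created only one, which is impossible since $\psi$ is a state.
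\end{proof}

\begin{lemma}\label{lem:count}
In any state $\psi$, at most $\omega^L+LK\Delta^{L-1}$ trails start at any given vertex $v_0$.
\end{lemma}

\begin{proof}
For $1\leq i<L$, call a path $v_0\ldots v_i$ {\em poor} if it extends to at most $K\Delta^{L-i-1}$ trails. There are at most $\Delta^i$ paths of length $i$ from $v_0$, so at most $LK\Delta^{L-1}$ trails from $v_0$ have a poor initial segment. Call the other trails from $v_0$ {\em good}.

Suppose $v_0\ldots v_i$ is not poor, $S$ is a set of at most $L$ colours, and $z$ is a hole. By (T3), for each $j$ with $i<j<L$, at most $LM\Delta^{L-i-1}$ of the trails extending this path have $\psi(v_j)\in S$. At most $\Delta^{L-i-1}$ of them end at $z$. Hence, by the choice of $K$:
\begin{enumerate}
\item[$(*)$] the path $v_0\ldots v_i$ extends to a trail with $v_L\neq z$ and with $\psi(v_j)\notin S$ for $i<j<L$.
\end{enumerate}

Define the {\em code} of a good trail to be $(\psi(v_1),\ldots,\psi(v_{L-1}),v_L)$. By (T2) we can recover the trail from its code, working backwards from $v_L$. It therefore suffices to show that once the first $i-1$ entries of a code are fixed, there are at most $\omega$ possible values for the $i$th. For each possible value choose one good trail realizing it. We claim that the vertices in position $i$ of the chosen trails are pairwise adjacent, which gives the bound.

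Let $v_0\ldots v_L$ and $v'_0\ldots v'_L$ be two of the chosen trails. If $i=L$ then Lemma \ref{lem:two} applies directly. If $i<L$ then $\psi(v_i)\neq\psi(v'_i)$. Use $(*)$ to rechoose the part of the first trail after $v_i$ so that it avoids the colour $\psi(v'_i)$. Then use $(*)$ to rechoose the part of the second trail after $v'_i$ so that it avoids the colours and the hole of the new first trail. Now Lemma \ref{lem:two} shows that $v_i$ and $v'_i$ are adjacent.
\end{proof}

\begin{lemma}\label{lem:switch}
Let $x$ be a vertex, and let $\fa$ and $\fb$ be sets of states such that $x$ is a hole in every member of $\fa$. Suppose $\fb$ contains every state whose set of holes is obtained from that of a member of $\fa$ by replacing $x$ with a vertex at distance at most $L$ from $x$. Then $|\fa|\leq\frac\delta4|\fb|$.
\end{lemma}

\begin{proof}
In any state, all $q$ colours appear on the neighbourhood of each hole. Hence at least $2q-\Delta\geq\omega+2\delta\Delta$ colours appear there exactly once.

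Start with a state in $\fa$, let $v_0=x$, and do the following for $i=0,\ldots,L-1$. The vertex $v_i$ is a hole of the current state. Choose a colour $c_i\notin\{c_0,\ldots,c_{i-1}\}$ that currently appears exactly once on $N(v_i)$ and, if $i\geq1$, fewer than $M$ times on $N(v_{i-1})$. The number of choices is at least
$$\omega+2\delta\Delta-L-\Delta/M\geq\omega+\delta\Delta.$$
Let $v_{i+1}$ be the neighbour of $v_i$ with colour $c_i$. Uncolour $v_{i+1}$ and give $v_i$ the colour $c_i$. The result is again a state.

The final state $\psi$ lies in $\fb$, since the hole $x$ has been replaced by $v_L$. The class of colour $c_i$ changed exactly once, when $v_i$ replaced $v_{i+1}$ in it. Thus in $\psi$ the vertex $v_i$ has colour $c_i$, it is the only neighbour of $v_{i+1}$ with this colour, and for $i\geq 1$ this colour appears at most $M$ times on $N(v_{i-1})$. So $v_0\ldots v_L$ is a trail in $\psi$. From $\psi$ and this trail we can recover both the initial state and the colours $c_i$. Lemma \ref{lem:count} now gives
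$$|\fa|\,(\omega+\delta\Delta)^L\leq|\fb|\left(\omega^L+LK\Delta^{L-1}\right).$$
Since $\omega\leq2\Delta$ and $\Delta$ is large, it follows that
\[
|\fa|\leq\left(\Big(\frac2{2+\delta}\Big)^L+\frac{LK}{\delta^L\Delta}\right)|\fb|\leq\frac\delta4|\fb|.\qedhere
\]
\end{proof}

We need the Local Lemma in its lopsided form (see \cite{erdoss91,molloyrbook}):

\begin{lemma}[Lopsided Local Lemma]
Suppose that each event $A$ in a finite family is assigned a set $\Gamma(A)$ of at most $d$ events of the family, with $A\in\Gamma(A)$. Suppose that $\Pr(A\mid E)\leq p$ whenever $E$ has positive probability and is an intersection of complements of events outside $\Gamma(A)$. If $4pd\leq1$, then with positive probability none of the events occurs.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Choose a state uniformly at random and let $U$ be its set of holes. Put $m=\lceil\delta\Delta\rceil$, and let $A_v$ be the event that $|N(v)\cap U|\geq m$. Let $\Gamma(A_v)$ consist of the events $A_w$ with $w$ at distance at most $L+2$ from $v$. There are at most $2\Delta^{L+2}$ of these.

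Let $E$ be an intersection of complements of events outside $\Gamma(A_v)$, with $\Pr(E)>0$. Then $E$ is determined by the holes at distance at least $L+2$ from $v$. So for $x\in T\subseteq N(v)$ we can apply Lemma \ref{lem:switch}, taking $\fa$ to be the set of states in $E$ with $T\subseteq U$, and $\fb$ to be the set of states in $E$ with $T\setminus\{x\}\subseteq U$. By induction on $|T|$ we get $\Pr(T\subseteq U\mid E)\leq(\delta/4)^{|T|}$. Therefore
$$\Pr(A_v\mid E)\leq\binom\Delta m\Big(\frac\delta4\Big)^m\leq\Big(\frac e4\Big)^m.$$
For large $\Delta$ we have $8\Delta^{L+2}(e/4)^m\leq1$, so there is a state in which no $A_v$ occurs. Its holes induce a graph of maximum degree less than $m$, which we colour greedily with $m$ new colours. Thus $\chi\leq q+m\leq\frac12(\Delta+\omega)+2\delta\Delta+2\leq\frac12(\Delta+\omega)+\epsilon\Delta$.
\end{proof}

\section{Handling large cliques}\label{sec:large}

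We use two results on graphs whose vertices are partitioned. The first is Haxell's condition for an independent transversal, and the second is proved in the appendix.

\begin{theorem}[\cite{haxell01}]\label{thm:haxell}
Let $H$ have maximum degree at most $k$, where $k\geq1$. If $V(H)$ is partitioned into parts of size at least $2k$, then some stable set of $H$ contains exactly one vertex from each part.
\end{theorem}

\begin{theorem}\label{thm:prime}
Let $p$ be an odd prime and let $H$ have maximum degree less than $p/2$. If $V(H)$ is partitioned into parts of size $p-1$, then $H$ has a proper $(p-1)$-colouring in which every colour appears once on each part.
\end{theorem}

For $k\geq1$ let $\sigma(k)=p-1$, where $p$ is the least prime greater than $2k$, and let $\sigma(0)=0$. The function $\sigma$ is nondecreasing, and
\begin{equation}\label{eq:sigma}
\sigma(k)=(2+o(1))k\ \text{ as }k\to\infty,\qquad\sigma(k)\leq\tfrac52k\ \text{ for all }k.
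\end{equation}
The first estimate follows from the Prime Number Theorem. For $k\geq13$ the second follows from Nagura's theorem \cite{nagura52} that there is a prime between $n$ and $6n/5$ whenever $n\geq25$. For $k=1,\ldots,12$ the values of $\sigma(k)$ are $2,4,6,10,10,12,16,16,18,22,22,28$.

\begin{corollary}\label{cor:strong}
Let $H$ have maximum degree at most $k$, and let $r\geq\sigma(k)$ be an integer. If $V(H)$ is partitioned into parts of size at most $r$, then $H$ has a proper $r$-colouring in which no colour appears twice on a part.
\end{corollary}

\begin{proof}
We may assume $k\geq1$. Add isolated vertices so that each part has size $r$. Since $\sigma(k)\geq2k$, we can apply Theorem \ref{thm:haxell} repeatedly to remove $r-\sigma(k)$ stable sets, each containing one vertex from every part. Make these colour classes, and apply Theorem \ref{thm:prime} to what remains.
\end{proof}

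We now turn to the maximum cliques. Like Kostochka \cite{kostochka80} and King \cite{king11}, we control their intersections with a lemma of Hajnal:

\begin{lemma}[\cite{hajnal65}]\label{lem:hajnal}
Every nonempty collection $\fc$ of maximum cliques in a graph satisfies $|\bigcap\fc|+|\bigcup\fc|\geq2\omega$.
\end{lemma}

For $\omega\geq\frac23(\Delta+1)$ the next lemma is due to Cranston and Rabern \cite{cr15}, who deduced it from a result of Christofides, Edwards and King \cite{cek13}.

\begin{lemma}\label{lem:structure}
Let $G$ be vertex-transitive with $\omega>\frac35(\Delta+1)$. Then one of the following holds.
\begin{enumerate}
\item[(a)] The maximum cliques partition $V(G)$.
\item[(b)] For some integers $t\geq1$ and $\ell\geq4$ we have $\omega=2t$, and $V(G)$ is partitioned into {\em rings}, each of which is partitioned into $\ell$ cyclically ordered {\em blocks} of size $t$. The maximum cliques are precisely the unions of two consecutive blocks of a ring.
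\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fc_v$ be the set of maximum cliques containing $v$, and let $B_v=\bigcap\fc_v$. By transitivity the sets $\fc_v$ are nonempty and all have the same size. Now $u\in B_v$ means that $\fc_v\subseteq\fc_u$, which is therefore equivalent to $\fc_v=\fc_u$. So the sets $B_v$, which we call blocks, partition $V(G)$. The automorphisms of $G$ permute them transitively, so they have a common size $t$. Since $\bigcup\fc_v$ lies in the closed neighbourhood of $v$, Lemma \ref{lem:hajnal} gives
$$t\geq2\omega-(\Delta+1)>\tfrac13\omega.$$
Every maximum clique is a union of blocks, so $\omega=t$ or $\omega=2t$. In the first case (a) holds.

In the second case, form a graph $R$ on the blocks by joining two of them when their union is a maximum clique. Then $R$ is vertex-transitive, of degree $d=|\fc_v|$. We have $d\geq2$, as otherwise $B_v$ would be a maximum clique. We also have $(d+1)t\leq\Delta+1<\frac{10}3t$, so $d=2$. Thus $R$ is a disjoint union of cycles of a common length $\ell$, and $\ell\neq3$ because $G$ has no clique of size $3t$. So (b) holds.
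\end{proof}

Call an edge of $G$ {\em external} if it lies in no maximum clique. In case (a) each vertex meets $\Delta+1-\omega$ external edges. Applying Corollary \ref{cor:strong} to the graph of external edges, with the maximum cliques as parts, we obtain:

\begin{corollary}\label{cor:disjoint}
In case (a) of Lemma \ref{lem:structure}, $\chi\leq\max\{\omega,\sigma(\Delta+1-\omega)\}$.
\end{corollary}

For case (b) we also need the fact that a connected vertex-transitive graph has a matching that misses at most one vertex \cite[Theorem 3.5.1]{godsilr}.

\begin{lemma}\label{lem:rings}
In case (b) of Lemma \ref{lem:structure}:
\begin{enumerate}
\item[(1)] if $\ell$ is even then $\chi=\omega$;
\item[(2)] if $\ell$ is odd and $\ell\geq7$ then $\chi\leq\Delta+1-\lfloor2t/3\rfloor$;
\item[(3)] if $\ell=5$ then $\chi=\lceil5t/2\rceil$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each vertex meets $k=\Delta+1-3t$ external edges, and $k<t/3$. By (\ref{eq:sigma}) we have $\sigma(k)\leq t$, so we can apply Corollary \ref{cor:strong} to the graph of external edges, with the blocks as parts and $r=t$. This partitions $V(G)$ into sets $T_1,\ldots,T_t$, each of which has one vertex in every block and spans no external edge. Each $T_i$ therefore induces a disjoint union of $\ell$-cycles. If $\ell$ is even we use two colours on each $T_i$, which proves (1).

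Suppose $\ell\geq7$, and choose three pairwise nonconsecutive blocks in each ring, numbered $0$, $1$ and $2$. Let $Y$ consist, for all $i$, of the vertices of $T_i$ lying in the blocks numbered $i\bmod3$. Each $T_i\setminus Y$ induces a union of paths, so $G-Y$ is $2t$-colourable. A vertex of $Y$ has at most $\lceil t/3\rceil-1$ neighbours in $Y$ within its own block, and its other edges into $Y$ are external. Colouring $Y$ greedily gives
$$\chi\leq2t+\lceil t/3\rceil+k=\Delta+1-\lfloor2t/3\rfloor,$$
which proves (2).

Finally suppose $\ell=5$, and put $r=\lceil5t/2\rceil$. A stable set has at most two vertices in any ring, so $\chi\geq r$. Let $X$ be a ring and let $J$ be the complement of $G[X]$. The automorphisms of $G$ permute the rings, so $J$ is vertex-transitive. In $J$, each vertex has at least $t-k>t/2$ neighbours in each of the two blocks opposite its own. Hence any two vertices of a block have a common neighbour in $J$, and opposite blocks lie in the same component of $J$. So $J$ is connected, and it has a matching that misses at most one vertex. In other words, every ring can be partitioned into $r$ stable sets of size at most two.

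Form a graph $H$ whose vertices are these stable sets, two being adjacent when they lie in different rings and an edge of $G$ joins them. Then $H$ has maximum degree at most $2k$, and $\sigma(2k)\leq5k<r$. Apply Corollary \ref{cor:strong} to $H$, with one part for each ring, and give each vertex of $G$ the colour of its stable set. This is a proper $r$-colouring of $G$, which proves (3).
\end{proof}

\section{Combining the cases}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Let $\Delta$ be large in terms of $\epsilon$. If $\omega\leq\frac35(\Delta+1)$, then Theorem \ref{thm:small}, applied with $\epsilon/2$, gives $\chi\leq\frac45\Delta+\frac3{10}+\frac\epsilon2\Delta$, so (iii) holds. Otherwise Lemma \ref{lem:structure} applies.

In case (a) we have $\Delta+1-\omega<\frac25(\Delta+1)$, so (\ref{eq:sigma}) gives $\sigma(\Delta+1-\omega)\leq(\frac45+\epsilon)\Delta$. By Corollary \ref{cor:disjoint}, either (i) or (iii) holds.

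In case (b), Lemma \ref{lem:rings} gives (i) if $\ell$ is even and (ii) if $\ell=5$. For the other values of $\ell$ we use $t>\frac3{10}(\Delta+1)$ to get
$$\chi\leq\Delta+1-\lfloor2t/3\rfloor<\tfrac45(\Delta+1)+1,$$
so (iii) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N=\lceil(5\Delta+3)/6\rceil$. If $t$ is an integer with $3t\leq\Delta+1$, then
\begin{equation}\label{eq:N}
N\geq\left\lceil\tfrac52t-\tfrac13\right\rceil=\left\lceil\tfrac52t\right\rceil.
\end{equation}
For the first assertion, apply Theorem \ref{thm:exact} with $\epsilon=\frac1{30}$. Outcome (i) gives $\chi=\omega$, outcome (ii) gives $\chi\leq N$ by (\ref{eq:N}) with $t=\omega/2$, and outcome (iii) gives $\chi\leq\frac56\Delta\leq N$.

Now let $\Delta$ be arbitrary, suppose $\omega\geq\frac23(\Delta+1)$, and apply Lemma \ref{lem:structure}. In case (a), (\ref{eq:sigma}) shows that the integer $\sigma(\Delta+1-\omega)$ is at most $\frac56(\Delta+1)$, which is less than $N+1$. So Corollary \ref{cor:disjoint} gives $\chi\leq\max\{\omega,N\}$. In case (b) we must have $\Delta+1=3t$. Each of the three bounds in Lemma \ref{lem:rings} is then at most $\lceil5t/2\rceil$, and (\ref{eq:N}) gives $\chi\leq N$.
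\end{proof}

\appendix

\section{Proving the strong colouring theorem}

It remains to prove Theorem \ref{thm:prime}. We work with the graph polynomial, as Alon and Tarsi do \cite{alont92}, over the field $\F_p$. Parts of size $p-1$ enter through the fact that $(p-1)!\neq0$ in $\F_p$, as they do in the coloured Tverberg theorem of Blagojevi\'c, Matschke and Ziegler \cite{bmz15}.

Throughout, $D$ is the sum of the partial derivatives with respect to all the variables. It is a derivation, it kills the difference of any two variables, and it does not increase the degree in any variable. In characteristic $p$ the operator $D^p$ is the sum of the $p$th partial derivatives, so $D^p=0$.

\subsection{A lemma in two variables}

The following is an explicit form of a classical fact about tensor products of Jordan blocks in characteristic $p$ (see \cite{green62}).

\begin{lemma}\label{lem:basis}
Let $0\leq a,b\leq p-2$, and suppose $s=a+b+2-p$ is positive. Let $W$ be the space of polynomials in $\F_p[x,y]$ of degree at most $a$ in $x$ and at most $b$ in $y$, and let $W_0$ be the subspace of those divisible by $(x-y)^s$. Then there are $w_0,\ldots,w_{s-1}\in W$ such that the polynomials $D^jw_i$, for $0\leq i<s$ and $0\leq j<p$, form a basis of $W$ modulo $W_0$.
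\end{lemma}

\begin{proof}
Note that $s\leq\min\{a,b\}$. The dimension of $W/W_0$ is
$$(a+1)(b+1)-(a+1-s)(b+1-s)=s(a+b+2-s)=sp,$$
so we only need linear independence.

Let $w_i=x^ay^{p-1+i-a}$, which lies in $W$. The polynomial $D^{p-1}w_i$ is homogeneous of degree $i<p$ and is killed by $D$. In the coordinates $x-y$ and $y$, the operator $D$ is differentiation with respect to $y$. Hence $D^{p-1}w_i=\gamma_i(x-y)^i$ for some constant $\gamma_i$. Expanding $D^{p-1}$ and taking the coefficient of $x^i$ gives $\gamma_i=(p-1)!\binom ai$, which is nonzero.

Suppose a nontrivial combination $\sum\lambda_{i,j}D^jw_i$ is divisible by $(x-y)^s$, and let $j$ be least such that some $\lambda_{i,j}$ is nonzero. Applying $D^{p-1-j}$, we find that $\sum_{i<s}\lambda_{i,j}\gamma_i(x-y)^i$ is divisible by $(x-y)^s$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:prime}}

Let the parts be $V_1,\ldots,V_n$, order the vertices of $H$, and take a variable $x_v$ for each vertex $v$. Let $\fp$ be the space of polynomials over $\F_p$ of degree at most $p-2$ in each variable. It contains
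$$g_0=\prod_{i=1}^n\ \prod_{u,v\in V_i,\ u<v}(x_u-x_v).$$
Let $\Phi$ be the set of maps $V(H)\to\F_p\setminus\{0\}$ that are bijective on each part, and define a linear functional on $\fp$ by
$$\Lambda(g)=\sum_{\phi\in\Phi}\frac{g(\phi)}{g_0(\phi)}.$$
Then $\Lambda(g_0)=((p-1)!)^n\neq0$.

\begin{lemma}\label{lem:invariant}
$\Lambda(Dg)=0$ for every $g\in\fp$.
\end{lemma}

\begin{proof}
Transposing two values of $\phi$ within a part changes the sign of $g_0(\phi)$. So, up to a fixed nonzero factor, $\Lambda$ sends the monomial $\prod_vx_v^{\alpha_v}$ to
$$\prod_{i=1}^n\det\left(c^{\alpha_v}\right)_{v\in V_i,\ c\in\F_p\setminus\{0\}}.$$
Let $g\in\fp$ be such a monomial and fix $i$. It suffices to show that $\sum_{v\in V_i}\Lambda(\partial g/\partial x_v)=0$. Suppose the term of $v$ is nonzero. After $\alpha_v$ is lowered by one, the exponents on $V_i$ must be distinct, so they are $0,\ldots,p-2$ in some order. Since $\alpha_v\leq p-2$, there is a vertex $u\neq v$ in $V_i$ with $\alpha_u=\alpha_v$. The terms of $u$ and $v$ cancel, as their determinants differ by an exchange of rows. Every other term vanishes, as its determinant has two equal rows.
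\end{proof}

For $F\subseteq E(H)$ let $f_F=\prod_{uv\in F,\ u<v}(x_u-x_v)$, and note that $Df_F=0$.

\begin{lemma}\label{lem:edges}
For every $F\subseteq E(H)$ there is a polynomial $h$ with $Dh=0$, $f_Fh\in\fp$ and $\Lambda(f_Fh)\neq0$.
\end{lemma}

\begin{proof}
We add the edges one at a time. For $F=\emptyset$ take $h=g_0$. Suppose $h$ works for $F$, and let $uv\in E(H)\setminus F$ with $u<v$.

Let $d_F(z)$ be the number of edges of $F$ at a vertex $z$, and let $\fq$ be the space of polynomials of degree at most $p-2-d_F(z)$ in each $x_z$. These are exactly the polynomials $g$ with $f_Fg\in\fp$, so $h\in\fq$. Put $a=p-2-d_F(u)$ and $b=p-2-d_F(v)$. Since $uv\notin F$, both $d_F(u)$ and $d_F(v)$ are at most $(p-3)/2$, so $a+b\geq p-1$. Thus Lemma \ref{lem:basis} applies to the variables $x_u$ and $x_v$, and we take $s$, $W$, $W_0$ and $w_i$ from it.

We have $\fq=W\otimes\fq'$, where $\fq'$ consists of the members of $\fq$ that involve neither $x_u$ nor $x_v$. Every $g\in\fq$ can therefore be written as
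$$g\equiv\sum_{i=0}^{s-1}\sum_{j=0}^{p-1}(D^jw_i)\,g_{i,j}\pmod{W_0\otimes\fq'}$$
with uniquely determined $g_{i,j}\in\fq'$. The space $W_0\otimes\fq'$ is closed under $D$, and $D^pw_i=0$. Hence, with the convention that $g_{i,-1}=0$,
\begin{equation}\label{eq:D}
(Dg)_{i,j}=g_{i,j-1}+D(g_{i,j}).
\end{equation}

Let $g^*=\sum_iw_ih_{i,p-1}$ and $h'=h-D^{p-1}g^*$. Then $h'\in\fq$ and $Dh'=0$, and (\ref{eq:D}) shows that $h'_{i,p-1}=0$ for all $i$. Applying (\ref{eq:D}) to $h'$ gives $h'_{i,j-1}=-D(h'_{i,j})$, so all the $h'_{i,j}$ vanish by downward induction on $j$. Thus $h'\in W_0\otimes\fq'$, and we can write $h'=(x_u-x_v)h''$ with $Dh''=0$. Finally, Lemma \ref{lem:invariant} gives
$$\Lambda(f_Fh')=\Lambda(f_Fh)-\Lambda\big(D(f_FD^{p-2}g^*)\big)=\Lambda(f_Fh)\neq0.$$
So $h''$ works for $F\cup\{uv\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
Apply Lemma \ref{lem:edges} with $F=E(H)$. Since $\Lambda(f_Fh)\neq0$, there is a $\phi\in\Phi$ with $f_F(\phi)\neq0$. This $\phi$ is a proper colouring of $H$ that uses each of the $p-1$ nonzero elements of $\F_p$ once on each part.
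\end{proof}

\end{document}
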